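\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Haar}{Haar}

\begin{document}

\title{Von Neumann Algebras of $L^{2}$-Acyclic Lattices in Fuchsian Buildings Remember $L^{2}$-Torsion.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if $\Gamma$ is a torsion-free, type-preserving uniform lattice of Euler characteristic zero in a Fuchsian building, then the $1$-bounded entropy of $L(\Gamma)$ equals $-\rho^{(2)}(\Gamma)$. Thus $L^{2}$-torsion is an invariant of the von Neumann algebra within this class of hyperbolic groups. For sufficiently thick right-angled buildings the entropy is a positive multiple of the covolume, so $L(\Gamma)$ determines the covolume and has trivial fundamental group. The main step is an exact computation of microstates free entropy for a family of non-convex multi-matrix models, at every value of the coupling.
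\end{abstract}

\maketitle

\section{Introduction.}

Voiculescu's microstates free entropy \cite{V2,V3} measures how many tuples of $N\times N$ matrices approximate given generators of a tracial von Neumann algebra $M$. Jung \cite{J1} found that, under a condition he called strong $1$-boundedness, the answer does not depend much on the generators. Hayes \cite{H} turned this into a numerical invariant, the \emph{$1$-bounded entropy} $h(M)$. Roughly speaking, $M$ has $e^{h(M)N^{2}}$ approximate representations of size $N$ up to conjugacy and small perturbation, and $M$ is strongly $1$-bounded exactly when $h(M)<\infty$.

Building on \cite{J2}, Shlyakhtenko \cite{S} proved that $h(L(\Gamma))<\infty$ if $\Gamma$ is finitely presented and sofic and $\beta_{1}^{(2)}(\Gamma)=0$; another proof is given in \cite{HJK2}. These arguments need a certain Fuglede--Kadison determinant to be nonzero, but they do not say what $h(L(\Gamma))$ is. Indeed, Hayes, Jekel and Kunnawalkam Elayavalli record in \cite{HJK1} that no algebra with $0<h(M)<\infty$ was known. The question has gained weight since the free group factors were shown to be isomorphic \cite{O1}. The value of $\beta_{1}^{(2)}(\Gamma)$ is not an invariant of $L(\Gamma)$, and one would like to know which $L^{2}$-invariants of a group, if any, its von Neumann algebra does determine.

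When all $L^{2}$-Betti numbers vanish, the natural candidate is the $L^{2}$-torsion $\rho^{(2)}(\Gamma)$, which generalizes the volume of a hyperbolic $3$-manifold \cite{L}. The main result of this paper (Theorem \ref{thm:main}) is the formula
\[
h(L(\Gamma))=-\rho^{(2)}(\Gamma)
\]
for every group $\Gamma$ of Euler characteristic zero that acts freely, cocompactly and preserving types on a Fuchsian building. These groups are finitely presented and hyperbolic. We show that the torsion is nonzero as soon as every edge lies in at least $38$ chambers. To our knowledge, this is the first computation of a finite nonzero $1$-bounded entropy for a finitely presented group. It has the flavor of the results of \cite{LT,H2}, which compute the entropy of algebraic actions by determinants, although here the equations to be solved are not linear.

For a concrete example, take the graph product over a $2k$-cycle, $k\geq20$, of cyclic groups whose orders alternate between $2k-2$ and $2k$, and let $\Gamma$ be its commutator subgroup. Then $L(\Gamma)$ has trivial fundamental group, and subgroups of $\Gamma$ of different finite indices have non-isomorphic von Neumann algebras. This group has the Haagerup property, so rigidity theorems for lattices with property (T), such as \cite{O2}, do not apply to it. By contrast, the corresponding lattices in the hyperbolic plane itself, the surface groups, all give free group factors \cite{S2}.

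The proof compares two volumes. The group has a presentation with $m+1$ generators and $m$ relators, and we consider the tuples of unitary matrices that satisfy the relators up to $\epsilon$ and give trace nearly zero to the words that are nontrivial in $\Gamma$. A local analysis, which sharpens Jung's iteration \cite{J2,HJK2}, shows that each approximate representation accounts for volume $(c\epsilon)^{mN^{2}}e^{\rho^{(2)}(\Gamma)N^{2}}$. The difficult part is to show that the total volume is $(c\epsilon)^{mN^{2}}$, as if the relators were independent Haar unitaries. This is a statement about a lattice gauge theory at all couplings, whereas general results on such models, such as \cite{C}, require strong coupling.

We obtain the total volume from a variational problem. A maximizer satisfies a Schwinger--Dyson equation on the building; that the equation lifts to the universal cover is the observation of Eguchi and Kawai \cite{EK}. We use the equation to push an observable out along galleries. The results converge in $L^{2}$ to a single operator, which is measurable at infinity and commutes with a relator. An argument in the spirit of \cite{Da} shows that this operator is a scalar, and this decouples the relators.

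We expect the formula to hold much more generally, in particular for cusped hyperbolic $3$-manifolds, but we do not prove this; see Conjecture \ref{conj}.

\section{Estimates on Free Entropy and Covering Numbers.}

\subsection{Preliminaries and notation.}

Let $W$ be the group generated by the reflections $s_{1},\dots,s_{p}$ in the consecutive sides of a compact hyperbolic polygon whose angles are submultiples of $\pi$. A \emph{Fuchsian building} is a building of type $W$, realized as a $2$-complex $X$ whose $2$-cells, the chambers, are copies of the polygon. It is CAT$(-1)$, hence contractible. We refer to \cite{B1,B2,D} for background. We always assume that each edge of type $s$ lies in exactly $q_{s}+1$ chambers, with $1\leq q_{s}<\infty$, and we put $q=\min_{s}q_{s}$. For $w\in W$, let $|w|$ be its length and let $q_{w}$ be the product of the $q_{s}$ along a reduced word for $w$. We orient the edges so that the boundary of every chamber reads $e_{1}e_{2}\cdots e_{p}$, with $e_{i}$ of type $s_{i}$.

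Order the generators starting with $s_{1}<s_{p}$, and call the lexicographically first reduced word for an element of $W$ its \emph{normal form}. An initial segment of a normal form is a normal form. Fix a chamber $c_{0}$. Each chamber $c$ is joined to $c_{0}$ by exactly one gallery whose type is a normal form; we call this word the \emph{address} of $c$. There are $q_{w}$ chambers with address $w$. These galleries make the set of chambers into a tree with root $c_{0}$. We say that an edge is \emph{crossed} if one of the galleries passes through it. The chambers that contain a crossed edge $e$ of type $s$ are one chamber $c$ and $q_{s}$ children of $c$. We call $e$ an \emph{exit edge} of $c$ and the \emph{entry edge} of these children.

Throughout this section, $\Gamma$ acts on $X$ freely and preserving types, and $Y=\Gamma\backslash X$ is a finite complex with $m$ faces and \emph{Euler characteristic zero}. A cell of $X$ has a type $J\subset\{s_{1},\dots,s_{p}\}$ which generates a finite group $W_{J}$, and it lies in $n_{J}=\sum_{w\in W_{J}}q_{w}$ chambers. So our assumption reads
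\begin{equation}\label{eq:euler}
\sum_{J}(-1)^{|J|}/n_{J}=0.
\end{equation}
It enters through the following standard consequence (compare \cite[Chapter 17]{D} and \cite{Dy}).

\begin{lem}\label{lem:div}
The series $\sum_{w}q_{w}^{-1}$ diverges. It still diverges when restricted to the normal forms beginning with $s_{1}$, or to those beginning with $s_{p}$.
\end{lem}

\begin{proof}
Suppose that the sum $Z$ is finite. Each $w$ is uniquely the product of a shortest coset representative and an element of $W_{J}$, and lengths add. Hence the elements $w$ with $|ws|<|w|$ for all $s\in J$ contribute $Z/n_{J}$. Only the identity has no such $s$, so inclusion--exclusion gives $1=Z\sum_{J}(-1)^{|J|}/n_{J}$, contradicting \eqref{eq:euler}. Now take $J=\{s_{1},s_{p}\}$. The series still diverges over the elements $u$ that are shortest in $W_{J}u$, and for such $u$ the normal forms of $s_{1}u$ and $s_{p}u$ begin with $s_{1}$ and $s_{p}$ respectively.
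\end{proof}

Choose a maximal tree in the $1$-skeleton of $Y$. There remain $m+1$ edges $x_{0},\dots,x_{m}$, which generate a free group $F$. Collapsing the tree turns every edge path of $Y$ or of $X$ into an element of $F$. Let $R$ be the kernel of $F\to\Gamma$; a closed path in $Y$ gives an element of $R$ if and only if it lifts to a loop in $X$. We arrange that $x_{0}\notin R$, so that $x_{0}$ has infinite order in $\Gamma$. If $z$ is a vertex of a chamber $c$, we write $r_{c,z}$ for the boundary loop of $c$ based at $z$, and $r_{c}$ for the one starting with $e_{1}$.

A \emph{character} of $F$ is a normalized, conjugation invariant, positive definite function. A tuple $U\in U(N)^{m+1}$ has the character $\sigma_{U}(g)=\tr U_{g}$, where $\tr$ is the normalized trace. The free entropy of a character $\sigma$ is
\[
\chi(\sigma)=\inf_{\cO\ni\sigma}\limsup_{N\to\infty}\frac{1}{N^{2}}\log\Haar\{U:\sigma_{U}\in\cO\},
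\]
where $\cO$ runs over the open neighborhoods of $\sigma$. The function $\chi$ is upper semicontinuous and $\chi\leq0$. By asymptotic freeness \cite{V1}, it vanishes at the regular character of $F$. We work on the compact set
\[
\K=\{\sigma:\ \sigma\text{ is real-valued and vanishes outside }R\}.
\]
It contains the regular character of $F$ and the regular character $\tau_{\Gamma}=1_{R}$ of $\Gamma$. Given $\sigma\in\K$, we let $(M,\tau)$ be its GNS von Neumann algebra and regard edge paths as unitaries in $M$. We write $\nu_{c}$ for the spectral measure of $r_{c}$. It is a symmetric measure on $\mathbb{T}=\mathbb{R}/2\pi\mathbb{Z}$ and depends only on the image of $c$ in $Y$.

For a probability measure $\nu$ on $\mathbb{T}$ with moments $\hat{\nu}_{j}=\int e^{ij\theta}d\nu$, and a smooth function $f$, put
\begin{align*}
\Sigma(\nu)&=\iint\log|e^{i\theta}-e^{i\theta'}|\,d\nu\,d\nu=-\sum_{j\geq1}|\hat{\nu}_{j}|^{2}/j,\\
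J_{\nu}(f)&=\frac{1}{2}\iint(f(\theta)-f(\theta'))\cot\frac{\theta-\theta'}{2}\,d\nu\,d\nu.
\end{align*}
A direct computation gives
\begin{equation}\label{eq:Jmono}
J_{\nu}(e^{ij\theta})=i\sum_{l=0}^{j-1}\hat{\nu}_{l}\hat{\nu}_{j-l},\qquad j\geq1.
\end{equation}
By induction on $j$, it follows that $J_{\nu}=0$ if and only if $\nu$ is the Haar measure.

Call a smooth map $\varphi:\mathbb{R}\to\mathbb{R}$ \emph{admissible} if it is odd, $\varphi'>0$ and $\varphi(\theta+2\pi)=\varphi(\theta)+2\pi$. We then set
\[
k_{\varphi}(\theta,\theta')=\log\frac{|e^{i\varphi(\theta)}-e^{i\varphi(\theta')}|}{|e^{i\theta}-e^{i\theta'}|},\qquad\Lambda_{\varphi}(\nu)=\iint k_{\varphi}\,d\nu\,d\nu.
\]
The kernel $k_{\varphi}$ is smooth on $\mathbb{T}^{2}$, and $\Sigma(\varphi_{*}\nu)=\Sigma(\nu)+\Lambda_{\varphi}(\nu)$. We will study the maximizers of
\begin{equation}\label{eq:functional}
\sigma\mapsto\chi(\sigma)+\sum_{c\in Y}\Lambda_{\varphi}(\nu_{c}),\qquad\sigma\in\K.
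\end{equation}
They exist by upper semicontinuity, and they have finite entropy.

\subsection{The Schwinger--Dyson equation.}

Fix an admissible $\varphi$ and a maximizer $\sigma$ of \eqref{eq:functional}. Put
\[
v_{c}(\theta)=-2\int\partial_{\theta}k_{\varphi}(\theta,\theta')\,d\nu_{c}(\theta'),\qquad V_{c,z}=v_{c}(r_{c,z})\in M.
\]
The function $v_{c}$ is smooth, real and odd. Differentiating $k_{\varphi}$ and symmetrizing gives
\begin{equation}\label{eq:kappa}
\kappa_{c}(f):=\int v_{c}f\,d\nu_{c}-J_{\nu_{c}}(f)=-J_{\varphi_{*}\nu_{c}}\big((\varphi'f)\circ\varphi^{-1}\big).
\end{equation}

\begin{lem}\label{lem:SD}
Let $z$ be an endpoint of an edge $e$ of $X$, and let $\xi=\sum_{c\ni e}V_{c,z}$. Let $a,a'$ be loops in $X$ based at $z$ which do not traverse $e$. Let $c$ be a chamber containing $e$, and let $r=r_{c,z}$. Then:
\begin{enumerate}
\item[(a)] $\tau(\xi a)=0$;
\item[(b)] $\tau(\xi f(r))=J_{\nu_{c}}(f)$ for every smooth $f$;
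\item[(c)] if $z$ is the origin of $e$, then $\tau(\xi ara'r^{*})=i\tau(a)\tau(a')-i\tau(ara'r^{*})$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that $z$ is the origin of $e$. For a loop $\gamma$ at $z$ define
\[
\dv\gamma=\sum_{\gamma=\gamma'e\gamma''}\sigma(\gamma')\sigma(e\gamma'')-\sum_{\gamma=\gamma'e^{-1}\gamma''}\sigma(\gamma'e^{-1})\sigma(\gamma'').
\]
We claim that
\begin{equation}\label{eq:SD}
\tau(\xi\gamma)=i\dv\gamma.
\end{equation}
This follows from an infinitesimal change of variables, as in \cite{V2}. We may compute $\chi$ by attaching an independent Haar unitary to \emph{every} edge of $Y$, since the products along the generators of the fundamental group are again independent Haar unitaries. Let $\bar{e}$ be the image of $e$ in $Y$, let $b=\gamma-\gamma^{-1}$, and let $\Phi_{t}$ be the map that replaces $U_{\bar{e}}$ by $\exp(tb(U))U_{\bar{e}}$. For small $t$, uniformly in $N$, this map is injective, because it differs from the identity by a map with $\Vert\cdot\Vert_{2}$-Lipschitz constant $O(t)$.

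The derivative of $b(U)$ in the direction $HU_{\bar{e}}$, $H\in\mathfrak{u}(N)$, is a signed sum of terms $AHB$, and the map $H\mapsto AHB$ has trace $N^{2}\tr A\tr B$. So the logarithm of the Jacobian of $\Phi_{t}$ is $N^{2}(t\delta+O(t^{2}))$. Here $\delta$ is given by the formula for $\dv b$, evaluated at $\sigma_{U}$ and summed over all passages through $\bar{e}$ in $Y$. At $\sigma$, a passage through a lift of $\bar{e}$ other than $e$ contributes nothing, since it cuts the path into two pieces that do not lie in $R$. Thus $\delta=\dv b$ at $\sigma$.

The map $\Phi_{t}$ replaces each closed path by an absolutely convergent real linear combination of paths homotopic to it in $Y$. It therefore induces a continuous map $\sigma\mapsto\sigma_{t}$ on characters which preserves $\K$, and
\[
\chi(\sigma_{t})\geq\chi(\sigma)+t\dv b-O(t^{2}).
\]
The faces of $Y$ containing $\bar{e}$ correspond to the chambers containing $e$, and for these $\frac{d}{dt}\sigma_{t}(r_{c}^{j})|_{t=0}=j\tau(br_{c,z}^{j})$. Expanding $k_{\varphi}$ in a Fourier series, we see that $\sum_{c}\Lambda_{\varphi}(\nu_{c})$ changes by $it\tau(\xi b)+O(t^{2})$. Since $\sigma$ is a maximizer and $t$ may have either sign, $\tau(\xi b)=i\dv b$. Finally, $\sigma$ is real and the $v_{c}$ are odd, so both sides of \eqref{eq:SD} change sign when $\gamma$ is replaced by $\gamma^{-1}$. This proves \eqref{eq:SD}.

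Taking $\gamma=a$ gives (a), and taking $\gamma=ara'r^{-1}$ gives (c). Taking $\gamma=r^{j}$ and using \eqref{eq:Jmono} gives (b). If $z$ is the other endpoint of $e$, we conjugate by $e$. This does not affect (b), and (a) holds because $\dv(eae^{-1})=0$.
\end{proof}

\subsection{The main estimate.}

The next lemma says that each relator satisfies its own one-matrix equation, as though the others were absent.

\begin{lem}\label{lem:main}
If $\sigma$ maximizes \eqref{eq:functional}, then $\varphi_{*}\nu_{c}$ is the Haar measure for every $c$.
\end{lem}

\begin{proof}
Fix a chamber $c_{0}$ and use it as the root. Let $z_{0}$ be the origin of its edge $e_{1}$. By \eqref{eq:kappa}, it is enough to show that $\kappa_{c_{0}}(f)=0$ for all $f$.

\emph{Step 1: pushing outward.} We define a path $\gamma_{c}$ from $z_{0}$ to a vertex of $c$ by induction. The path $\gamma_{c_{0}}$ is trivial. If $e$ is an exit edge of $c$, prolong $\gamma_{c}$ along the boundary of $c$ until it first meets $e$, moving in the positive direction if $c=c_{0}$ and away from the entry edge otherwise. The result is $\gamma_{c'}$ for all the children $c'$ across $e$. It does not traverse $e$. Put
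\[
\tilde{r}_{c}=\gamma_{c}r_{c,z}\gamma_{c}^{-1},\qquad\tilde{V}_{c}=v_{c}(\tilde{r}_{c}),
\]
where $z$ is the end of $\gamma_{c}$. Note that $\tilde{r}_{c}\in M$ is unchanged if $\gamma_{c}$ is prolonged along the boundary of $c$, and that the loop $\tilde{r}_{c}$ uses only edges of $c$ and of its ancestors.

Say that $b\in L^{2}(M)$ \emph{avoids} a set of edges if it lies in the closed span of the loops at $z_{0}$ that traverse none of them. For a crossed edge $e$, conjugating Lemma \ref{lem:SD}(a),(b) gives
\begin{align}
\sum_{c'\ni e}\tau(\tilde{V}_{c'}b)&=0&&\text{if $b$ avoids $e$},\label{eq:a}\\
\sum_{c'\ni e}\tau(\tilde{V}_{c'}f(\tilde{r}_{c}))&=J_{\nu_{c}}(f)&&\text{if }c\ni e.\label{eq:b}
\end{align}
If $c$ has address $w$ and the word $wu$ is a normal form, define the self-adjoint element
\[
A_{c,u}=(-1)^{|u|}\sum_{c'}\tilde{V}_{c'},
\]
where $c'$ runs over the descendants of $c$ with address $wu$. By the \emph{edges of $(c,u)$} we mean the edges crossed between $c$ and these descendants. Repeated use of \eqref{eq:a} gives
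\begin{equation}\label{eq:retract}
\tau(A_{c,u}b)=\tau(\tilde{V}_{c}b)\qquad\text{if $b$ avoids the edges of }(c,u).
\end{equation}
The element $f(\tilde{r}_{c})$ avoids all the edges of $(c,u)$ except the first. So we may apply \eqref{eq:retract} to the children of $c$, and then \eqref{eq:b}, to obtain
\begin{equation}\label{eq:retract2}
\tau(A_{c,u}f(\tilde{r}_{c}))=\kappa_{c}(f)\qquad\text{if $u$ is not empty}.
\end{equation}

\emph{Step 2: the Gram matrix.} Write $\kappa_{c}=\kappa_{c}(v_{c})$ and $d_{c}=J_{\nu_{c}}(v_{c})$, so that $\Vert\tilde{V}_{c}\Vert_{2}^{2}=\kappa_{c}+d_{c}$. We claim that
\begin{equation}\label{eq:gram}
\tau(A_{c,u}A_{c,u'})=\kappa_{c}+\delta_{u,u'}\sum_{c'}d_{c'},
\end{equation}
where $c'$ runs over the chambers occurring in $A_{c,u}$. We argue by induction on $|u|+|u'|$. If both words are empty this is the identity just noted, and if exactly one is empty it is \eqref{eq:retract2}.

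Suppose that $u$ and $u'$ begin with different letters, corresponding to exit edges $e$ and $e'$ of $c$. By symmetry, assume that the prolongation of $\gamma_{c}$ meets $e$ first. Then $A_{c,u}$ avoids the edges of $(c,u')$. By \eqref{eq:retract} and \eqref{eq:retract2}, the left side of \eqref{eq:gram} is $\tau(A_{c,u}\tilde{V}_{c})=\kappa_{c}$.

Suppose now that $u=s\bar{u}$ and $u'=s\bar{u}'$. Let $c_{1},\dots,c_{n}$ be the children of $c$ across its edge $e$ of type $s$. The left side of \eqref{eq:gram} is $\sum_{i,j}\tau(A_{c_{i},\bar{u}}A_{c_{j},\bar{u}'})$. For $i\neq j$, two applications of \eqref{eq:retract} reduce the term to $\tau(\tilde{V}_{c_{i}}\tilde{V}_{c_{j}})$. For $i=j$ we use the induction hypothesis. The contributions of the $d_{c'}$ are as claimed, and what remains is
\[
\sum_{i}\Big(\kappa_{c_{i}}+\sum_{j\neq i}\tau(\tilde{V}_{c_{j}}\tilde{V}_{c_{i}})\Big)=-\sum_{i}\tau(\tilde{V}_{c}\tilde{V}_{c_{i}})=\kappa_{c}.
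\]
The first equality is \eqref{eq:b} for the chamber $c_{i}$, and the second is \eqref{eq:b} for the chamber $c$. This proves \eqref{eq:gram}.

\emph{Step 3: the limit.} For a finite set $\Omega$ of nonempty normal forms, put
\[
Z_{\Omega}=\sum_{u\in\Omega}q_{u}^{-1},\qquad A_{\Omega}=\frac{1}{Z_{\Omega}}\sum_{u\in\Omega}q_{u}^{-1}A_{c_{0},u}.
\]
The $d_{c}$ take finitely many values, and $q_{u}$ chambers occur in $A_{c_{0},u}$. So \eqref{eq:gram} gives
\[
|\tau(A_{\Omega}A_{\Omega'})-\kappa_{c_{0}}|\leq\frac{\max_{c}|d_{c}|}{Z_{\Omega}Z_{\Omega'}}\sum_{u\in\Omega\cap\Omega'}q_{u}^{-1}\leq\frac{\max_{c}|d_{c}|}{Z_{\Omega}}.
\]
Hence there is a self-adjoint $E\in L^{2}(M)$ such that $A_{\Omega}\to E$ whenever $Z_{\Omega}\to\infty$, and $\Vert E\Vert_{2}^{2}=\kappa_{c_{0}}$. By Lemma \ref{lem:div}, we can obtain $E$ using only words that begin with $s_{1}$, or only words that begin with $s_{p}$. Write $r=r_{c_{0}}$ and $V=\tilde{V}_{c_{0}}$. By \eqref{eq:retract2}, and by \eqref{eq:retract} with $b=1$,
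\begin{equation}\label{eq:E}
\tau(Ef(r))=\kappa_{c_{0}}(f),\qquad\tau(E)=\tau(V)=0.
\end{equation}
The last equality holds because $v_{c_{0}}$ is odd and $\nu_{c_{0}}$ is symmetric.

\emph{Step 4: the limit is a scalar.} If the address of $c$ begins with $s_{p}$, then $\gamma_{c}$ begins with $e_{1}\cdots e_{p-1}=re_{p}^{-1}$. So $r^{*}\tilde{r}_{c}r$ is represented by a loop that uses only edges of chambers whose address begins with $s_{p}$. It follows that $E'=r^{*}Er$ avoids the edges of $(c_{0},u)$ whenever $u$ begins with $s_{1}$; in particular, it avoids $e_{1}$. Approximating $E$ by means of such words $u$ and using \eqref{eq:retract}, we get
\[
\tau(EE')=\tau(VE')=\tau(VE)=\kappa_{c_{0}},
\]
since $V$ commutes with $r$. Both $E$ and $E'$ have squared norm $\kappa_{c_{0}}$, so $E=E'$.

Thus $E$ commutes with $r$ and belongs to $L^{2}(Q)$, where $Q$ is the von Neumann algebra generated by the loops at $z_{0}$ that do not traverse $e_{1}$. Lemma \ref{lem:SD}(c) for the edge $e_{1}$ extends to all $a,a'\in Q$ by separate weak continuity. If $P$ is a spectral projection of $E$, then taking $a=P$ and $a'=1-P$ gives $\tau(P)\tau(1-P)=0$. So $E$ is a scalar. By \eqref{eq:E}, $E=0$ and $\kappa_{c_{0}}(f)=0$ for all $f$.
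\end{proof}

\subsection{Estimates on free entropy.}

\begin{thm}\label{thm:volume}
\textup{(a)} For every $\sigma\in\K$ and every admissible $\varphi$, we have $\chi(\sigma)\leq-\sum_{c\in Y}\Lambda_{\varphi}(\nu_{c})$.

\textup{(b)} For every symmetric probability measure $\nu$ on $\mathbb{T}$ there is $\sigma\in\K$ with $\nu_{c}=\nu$ for all $c$ and $\chi(\sigma)\geq m\Sigma(\nu)$.
\end{thm}

\begin{proof}
Let $\varphi_{t}(\theta)=(1-t)\theta+t\varphi(\theta)$, and let $\Pi(t)$ be the maximum of \eqref{eq:functional} for $\varphi_{t}$. Then $\Pi(0)=0$. We have
\[
\partial_{t}\Lambda_{\varphi_{t}}(\nu)=J_{(\varphi_{t})_{*}\nu}(\dot{\varphi}_{t}\circ\varphi_{t}^{-1}),
\]
and the second derivative in $t$ is bounded uniformly in $\nu$. By Lemma \ref{lem:main}, the first derivative vanishes when $\nu=\nu_{c}$ comes from a maximizer at time $t$. Using that maximizer as a competitor at time $t'$, we get $\Pi(t')\geq\Pi(t)-C|t'-t|^{2}$ for all $t,t'\in[0,1]$. Hence $\Pi$ is constant and $\Pi(1)=0$. This gives (a).

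If $\nu$ has a smooth positive density, choose $\varphi$ so that $\varphi_{*}\nu$ is the Haar measure. By Lemma \ref{lem:main}, a maximizer has $\nu_{c}=\nu$, and its entropy is $-m\Lambda_{\varphi}(\nu)=m\Sigma(\nu)$. For general $\nu$, convolve with a Poisson kernel, which does not decrease $\Sigma$, and pass to a limit in $\K$ using upper semicontinuity.
\end{proof}

\subsection{Small singular values.}

Let
\[
D=\Big(\frac{\partial r_{c}}{\partial x_{j}}\Big)_{c\in Y,\ 1\leq j\leq m}\in M_{m}(\mathbb{Z}F)
\]
be the matrix of Fox derivatives with the column of $x_{0}$ removed. For $\sigma\in\K$, let $\pi$ be the GNS representation of the character $\sigma^{2}$, and let $\mu_{\sigma}$ be the spectral measure of $|\pi(D)|$. This measure has total mass $m$ and depends continuously on $\sigma$. We put
\[
\mu=\mu_{\tau_{\Gamma}},\qquad\Delta=\int\log x\,d\mu(x).
\]
The cellular coboundary maps of $Y$ with coefficients in $\pi$ are
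\[
(d^{0}a)(e)=a(o(e))-\pi(e)a(t(e)),\qquad(d^{1}\vartheta)(c)=\sum_{i=1}^{p}\pi(e_{1}\cdots e_{i-1})\vartheta(e_{i}),
\]
where $o(e)$ and $t(e)$ are the origin and the end of $e$. The restriction of $d^{1}$ to the edges $x_{1},\dots,x_{m}$ is $\pi(D)$. The composition $d^{1}d^{0}$ need not vanish: $(d^{1}d^{0}a)(c)=(1-\pi(r_{c}))a(o(e_{1}))$. Let $\delta_{c}$ be the trace vector placed at the face $c$.

\begin{lem}\label{lem:small}
There is a constant $C$ such that the following hold for all $\sigma\in\K$.

\textup{(a)} $\langle(d^{1}d^{1*}+\lambda^{2})^{-1}\delta_{c},\delta_{c}\rangle\leq2/(\lambda\sqrt{q})$ for $0<\lambda\leq\sqrt{q}$.

\textup{(b)} $\mu_{\sigma}([0,\lambda])\leq C\sqrt{\lambda}$ for all $\lambda>0$ with $\lambda\geq\max_{c}\Vert r_{c}-1\Vert_{\infty}$.

In particular, $\mu(\{0\})=0$ and $\Delta$ is finite.
\end{lem}

\begin{proof}
(a) The left side is the minimum of $\Vert\vartheta\Vert^{2}+\lambda^{-2}\Vert\delta_{c}-d^{1}\vartheta\Vert^{2}$ over $1$-cochains $\vartheta$. We first construct a scalar cochain on $X$, taking a lift $c_{0}$ of $c$ as the root. Consider functions $\omega$ on the nonnegative integers which equal $1$ up to some $n\geq0$, take a value in $[0,1]$ at $n+1$, and vanish afterwards. By Lemma \ref{lem:div}, we can choose such an $\omega$ with
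\[
Z:=\sum_{w}\omega(|w|)q_{w}^{-1}=\sqrt{q}/\lambda.
\]
Put $a(w)=\omega(|w|)q_{w}^{-1}/Z$, and let $b(w)$ be the sum of $a(w')$ over the normal forms $w'$ that begin with $w$. Since $\omega(i+j)\leq\omega(i)\omega(j)$, we have $b(w)\leq\omega(|w|)q_{w}^{-1}$. Give the entry edge of each chamber with address $w$ the value $(-1)^{|w|-1}b(w)$, and all other edges the value $0$. Then $\delta_{c_{0}}-d^{1}\vartheta$ equals $(-1)^{|w|}a(w)$ on the chambers with address $w$. Hence
\[
\Vert\vartheta\Vert^{2}\leq\sum_{w}\frac{q_{w}}{q}b(w)^{2}\leq\frac{Z}{q},\qquad\Vert\delta_{c_{0}}-d^{1}\vartheta\Vert^{2}=\sum_{w}q_{w}a(w)^{2}\leq\frac{1}{Z}.
\]

The incidence graph of chambers and crossed edges is a tree. We can therefore choose paths $\beta_{c'}$ and $\beta_{e}$, leading from the base vertex of $c'$ and from the origin of $e$ to the base vertex of $c_{0}$, such that $\beta_{c_{0}}$ is trivial and $\beta_{c'}=e_{1}\cdots e_{i-1}\beta_{e}$ in $F$ whenever the crossed edge $e$ is the $i$-th edge of $c'$. Multiply the value on $e$ by $\pi(\beta_{e})$, and add up over the lifts of each edge of $Y$. Different lifts of a cell give paths with different images in $\Gamma$, hence orthogonal vectors. So we obtain a cochain on $Y$ with the same two norms, and (a) follows from the choice of $Z$.

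(b) We may assume that $\lambda\leq1$. All dimensions below are Murray--von Neumann dimensions, and $C$ may change from line to line. By (a), a submodule on which $\Vert d^{1*}\zeta\Vert\leq\eta\Vert\zeta\Vert$ has dimension at most $4m\eta$.

Let $T$ consist of the maximal tree and the edge $x_{0}$. Splitting the edges into $T$ and its complement, write $d^{1}=(d_{T}^{1},\pi(D))$, and let $d_{T}^{0}$ be the part of $d^{0}$ with values on $T$. Up to multiplication on both sides by matrices that are bounded together with their inverses, the square matrix $d_{T}^{0}$ is $\operatorname{diag}(1-\pi(x_{0}),1,\dots,1)$. Since $\pi(x_{0})$ is a Haar unitary, the spectral subspace $\mathcal{V}_{0}$ of $|d_{T}^{0*}|$ for $[0,\sqrt{\lambda}]$ has dimension at most $C\sqrt{\lambda}$.

Let $\mathcal{V}$ be the spectral subspace of $|\pi(D)^{*}|$ for $[0,\lambda]$. It has dimension $\mu_{\sigma}([0,\lambda])$. As $\Vert d^{1}d^{0}\Vert\leq C\lambda$, we have $\Vert d_{T}^{0*}d_{T}^{1*}\zeta\Vert\leq C\lambda\Vert\zeta\Vert$ for $\zeta\in\mathcal{V}$. If moreover $d_{T}^{1*}\zeta\perp\mathcal{V}_{0}$, then $\Vert d_{T}^{1*}\zeta\Vert\leq C\sqrt{\lambda}\Vert\zeta\Vert$, and so $\Vert d^{1*}\zeta\Vert\leq C\sqrt{\lambda}\Vert\zeta\Vert$. Such $\zeta$ form a submodule of $\mathcal{V}$ whose dimension and codimension are both at most $C\sqrt{\lambda}$.
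\end{proof}

\subsection{$1$-bounded entropy.}

Let $a_{N}$ be the diagonal matrix whose entries are the $N$-th roots of unity. For a set $\cO$ of characters, put
\[
\Xi_{N}(\cO)=\{U\in U(N)^{m}:\sigma_{(a_{N},U)}\in\cO\}.
\]
We use the norm $\Vert U\Vert_{2}^{2}=\sum_{j}\tr U_{j}^{*}U_{j}$, and write $K_{\delta}$ for the number of $\delta$-balls needed to cover a set. The $1$-bounded entropy is defined by covering numbers of microstates in which one diffuse element is held fixed \cite[Section 2]{H}. It does not depend on the choices and agrees with the version counting unitary orbits \cite[Appendix A]{H}. Holding $x_{0}$ fixed, and replacing microstates of unitaries by nearby unitaries, we have
\[
h(L(\Gamma))=\sup_{\delta>0}\ \inf_{\cO\ni\tau_{\Gamma}}\ \limsup_{N\to\infty}\frac{1}{N^{2}}\log K_{\delta}(\Xi_{N}(\cO)).
\]

We need three further elementary facts. First, for $\sigma\in\K$,
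\begin{equation}\label{eq:chiXi}
\chi(\sigma)=\inf_{\cO\ni\sigma}\limsup_{N\to\infty}\frac{1}{N^{2}}\log\Haar\Xi_{N}(\cO).
\end{equation}
Indeed, $x_{0}$ is a Haar unitary under $\sigma$. A unitary matrix whose spectral measure is nearly uniform is $\Vert\cdot\Vert_{2}$-close to a conjugate of $a_{N}$, and such matrices have Haar measure tending to $1$. So \eqref{eq:chiXi} follows from Fubini's theorem and conjugation invariance.

Second, let $\mathcal{L}$ be the Lebesgue measure on $\mathfrak{u}(N)^{m}$ that agrees with Haar measure at the identity. The volume formula for $U(N)$ and Stirling's formula give
\begin{equation}\label{eq:ball}
\lim_{N\to\infty}\frac{1}{N^{2}}\log\mathcal{L}\{H:\Vert H\Vert_{2}\leq\sqrt{m}\,\epsilon\}=m\big(\log\epsilon-\tfrac{1}{4}\big).
\end{equation}
The Jacobian of the exponential map at $H$ lies between $e^{-C\Vert H\Vert_{\infty}N^{2}}$ and $1$ when $\Vert H\Vert_{\infty}\leq1$, and it is always at most $1$. The constant in \eqref{eq:ball} also appears in the semicircle law $\omega_{v}$ of variance $v$: we have $\iint\log|x-x'|\,d\omega_{v}\,d\omega_{v}=\frac{1}{2}\log v-\frac{1}{4}$.

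Third, let $D_{U}$ be the operator on $\mathfrak{u}(N)^{m}$ obtained from $D$ by replacing each $g\in F$ by conjugation by $(a_{N},U)_{g}$. It is the derivative, in the right trivialization, of the map $U\mapsto r(U)=(r_{c}(a_{N},U))_{c\in Y}$. Since $\Ad u$ has trace $N^{2}|\tr u|^{2}$, the counting measure of the singular values of $D_{U}$, divided by $N^{2}$, tends to $\mu_{\sigma}$ as $\sigma_{(a_{N},U)}\to\sigma\in\K$.

\begin{lem}\label{lem:upper}
$h(L(\Gamma))\leq\Delta$.
\end{lem}

\begin{proof}
Fix $\delta>0$ and let $h_{\delta}$ be the corresponding term of the supremum defining $h(L(\Gamma))$. We may assume that $h_{\delta}>-\infty$. Along some sequence $N\to\infty$ there are $\delta$-separated sets $\mathcal{P}_{N}\subset U(N)^{m}$, with $\liminf N^{-2}\log|\mathcal{P}_{N}|\geq h_{\delta}$, on which $\sigma_{(a_{N},U)}\to\tau_{\Gamma}$ uniformly. We will thicken these sets and apply Theorem \ref{thm:volume}(a).

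Fix $0<\eta<1/2$. Choose a smooth odd map $\phi:[-3,3]\to(-\pi,\pi)$ with $\phi'>0$ and $\phi'\geq2\pi(1-\eta)\,d\omega_{1}/dx$. The measure $\phi_{*}\omega_{1}$ has density at most $(1-\eta)^{-1}$ with respect to Haar measure, so $\Sigma(\phi_{*}\omega_{1})\geq-\eta$ by Parseval's identity. Therefore, for $v$ close to $1$,
\begin{equation}\label{eq:Iv}
I(v):=\iint\log\frac{|e^{i\phi(x)}-e^{i\phi(x')}|}{|x-x'|}\,d\omega_{v}\,d\omega_{v}\geq\tfrac{1}{4}-2\eta.
\end{equation}
Let $K$ bound the norm of $D$ in every unitary representation of $F$. Let $P$ be a real polynomial, positive on $[0,K^{2}]$, which approximates $(x+\lambda^{2})^{-1/2}$ there, and let $B=P(D^{*}D)\in M_{m}(\mathbb{R}F)$. Put $v_{c}=\tau_{\Gamma}((DB^{2}D^{*})_{cc})$. Since $\mu(\{0\})=0$, we can take $\lambda$ so small and the approximation so good that all the $v_{c}$ are close enough to $1$ for \eqref{eq:Iv} to hold, and
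\[
-\int\log P(x^{2})\,d\mu(x)\leq\Delta+\eta.
\]

Let $S_{1},\dots,S_{m}$ be $i$ times a standard free semicircular family, free from $L(\Gamma)$, and let $g\in F$ act by $g\#S_{j}=gS_{j}g^{-1}$. Let $\sigma_{\epsilon}$ be the character of the tuple consisting of $x_{0}$ and the unitaries $\exp(\epsilon(B\#S)_{j})x_{j}$, $1\leq j\leq m$. It is real. It vanishes outside $R$, because the algebra generated by the conjugates $gS_{j}g^{-1}$ is normalized by $\Gamma$ and orthogonal to the nontrivial elements of $\Gamma$. So $\sigma_{\epsilon}\in\K$.

For $U\in\mathcal{P}_{N}$, let $B_{U}=P(D_{U}^{*}D_{U})$ and consider the map
\[
\Psi_{U}(H)=\big(\exp(\epsilon(B_{U}H)_{j})U_{j}\big)_{j=1}^{m},\qquad H\in\mathfrak{u}(N)^{m},\quad\Vert H_{j}\Vert_{\infty}\leq3.
\]
We have $\Vert B_{U}H\Vert_{\infty}\leq C_{P}$. So for small $\epsilon$ these maps are injective, and their images for different $U$ are disjoint. Let $\cO$ be a neighborhood of $\sigma_{\epsilon}$, and let $H$ be $i$ times a tuple of independent standard GUE matrices. By asymptotic freeness \cite{V1,V4}, for large $N$ and every $U\in\mathcal{P}_{N}$, the probability that $\Psi_{U}(H)$ is defined and lies in $\Xi_{N}(\cO)$ is at least $1/2$. The Lebesgue measure of such an event is at least that of the centered ball of probability $1/2$, whose radius tends to $\sqrt{m}$. By \eqref{eq:chiXi} and \eqref{eq:ball},
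\begin{equation}\label{eq:up1}
\chi(\sigma_{\epsilon})\geq h_{\delta}+m\big(\log\epsilon-\tfrac{1}{4}\big)+\int\log P(x^{2})\,d\mu(x)-O(\epsilon).
\end{equation}

Under $\sigma_{\epsilon}$, the relator $r_{c}$ equals $1+\epsilon(DB\#S)_{c}+O(\epsilon^{2})$ in norm. The element $(DB\#S)_{c}$ is $i$ times a semicircular variable of variance $v_{c}$, since the conjugates $gS_{j}g^{-1}$, $g\in\Gamma$, are free. So for small $\epsilon$ the measure $\nu_{c}$ is supported in $[-3\epsilon,3\epsilon]$, and its dilation by $1/\epsilon$ tends to $\omega_{v_{c}}$. Choose an admissible $\varphi$ with $\varphi(\theta)=\phi(\theta/\epsilon)$ on this interval. Then $\Lambda_{\varphi}(\nu_{c})=-\log\epsilon+I(v_{c})+o(1)$, and Theorem \ref{thm:volume}(a) gives
\[
\chi(\sigma_{\epsilon})\leq m\big(\log\epsilon-\tfrac{1}{4}+2\eta\big)+o(1).
\]
Comparing with \eqref{eq:up1} and letting $\epsilon\to0$, we find that $h_{\delta}\leq\Delta+(2m+1)\eta$.
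\end{proof}

\begin{lem}\label{lem:lower}
$h(L(\Gamma))\geq\Delta$.
\end{lem}

\begin{proof}
In this proof $C$ depends only on the presentation of $\Gamma$, and $o(1)$ denotes a quantity that tends to zero with $\epsilon$, uniformly in $N$. By Theorem \ref{thm:volume}(b), there is $\sigma_{\epsilon}\in\K$ for which every $\nu_{c}$ is the semicircle law of variance $\epsilon^{2}$, and
\begin{equation}\label{eq:low1}
\chi(\sigma_{\epsilon})\geq m\big(\log\epsilon-\tfrac{1}{4}\big)-o(1).
\end{equation}
Then $\Vert r_{c}-1\Vert_{2}\leq\epsilon$ and $\Vert r_{c}-1\Vert_{\infty}\leq2\epsilon$. Since $\sigma_{\epsilon}$ vanishes outside $R$, it follows that $\sigma_{\epsilon}\to\tau_{\Gamma}$. For fixed $\lambda_{0}>\epsilon^{1/3}$, Lemma \ref{lem:small}(b) gives
\begin{align*}
\int\log\max(x,\epsilon^{1/3})\,d\mu_{\sigma_{\epsilon}}&=\int\log\max(x,\lambda_{0})\,d\mu_{\sigma_{\epsilon}}-\int_{\epsilon^{1/3}}^{\lambda_{0}}\mu_{\sigma_{\epsilon}}([0,t])\frac{dt}{t}\\
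&\geq\int\log\max(x,\lambda_{0})\,d\mu_{\sigma_{\epsilon}}-C\sqrt{\lambda_{0}}.
\end{align*}
Letting $\epsilon\to0$ and then $\lambda_{0}\to0$, we see that the left side is at least $\Delta-o(1)$.

Fix a small $\delta>0$ and an open neighborhood $\cO$ of $\tau_{\Gamma}$. For small $\epsilon$, there is a neighborhood $\cO'\subset\cO$ of $\sigma_{\epsilon}$ such that every $U\in\Xi:=\Xi_{N}(\cO')$ satisfies:
\begin{enumerate}
\item[(i)] $\Vert r(U)-1\Vert_{2}\leq\sqrt{m}\,\epsilon(1+\epsilon)$;
\item[(ii)] for each $\lambda\geq\epsilon^{1/3}$, at most $C\sqrt{\lambda}N^{2}$ singular values of $D_{U}$ lie in $[0,\lambda]$;
\item[(iii)] $\frac{1}{2N^{2}}\log\det(D_{U}^{*}D_{U}+\epsilon^{2/3})\geq\Delta-o(1)$.
\end{enumerate}
For (ii) it suffices to impose finitely many dyadic values of $\lambda$. We will bound the measure of $\Xi$ by cutting it into small pieces.

\emph{Linearization.} Suppose that a subset of $\Xi$ has $\Vert\cdot\Vert_{2}$-diameter at most $\alpha<1/2$. Subtract one of its points. By truncating singular values, each coordinate of each difference is the sum of a matrix of norm at most $\sqrt{\alpha}$ and a matrix of norm at most $2$ and rank at most $\alpha N$. Matrices of the second kind factor through $\mathbb{C}^{\lfloor\alpha N\rfloor}$, so by the volume bound they have an $\alpha$-net in operator norm with at most $(C/\alpha)^{4\alpha N^{2}}$ elements. Hence our set splits into at most $\exp(C\sqrt{\alpha}N^{2})$ pieces of operator norm diameter at most $C\sqrt{\alpha}$. Fix a point $U$ in one piece. Its other points have the form $U'=e^{H}U$ with $\Vert H\Vert_{2}\leq C\alpha$ and $\Vert H\Vert_{\infty}\leq C\sqrt{\alpha}$. By Taylor's formula,
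\begin{equation}\label{eq:taylor}
\Vert r(U')r(U)^{*}-1-D_{U}H\Vert_{2}\leq C\Vert H\Vert_{\infty}\Vert H\Vert_{2}\leq C\alpha^{3/2}.
\end{equation}

\emph{Halving the diameter.} Suppose that $\epsilon^{3/4}\leq\alpha\leq2\delta$. By (i) and \eqref{eq:taylor}, on each piece $\Vert D_{U}H\Vert_{2}\leq C\alpha^{4/3}$. The component of $H$ along the singular values greater than $\alpha^{1/4}$ therefore has norm at most $C\alpha^{13/12}$, which is at most $\alpha/8$ if $\delta$ is small. By (ii), the other component lies in a ball of radius $C\alpha$ in a space of dimension at most $C\alpha^{1/8}N^{2}$. That ball is covered by $\exp(C\alpha^{1/8}N^{2})$ balls of radius $\alpha/8$. So a subset of $\Xi$ of diameter at most $\alpha$ is a union of at most $\exp(C\alpha^{1/8}N^{2})$ sets of diameter at most $\alpha/2$.

We iterate this starting from $\alpha=2\delta$, and then linearize once more. The exponents form a geometric series. Thus $\Xi$ is a union of at most
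\[
K_{\delta}(\Xi_{N}(\cO))\exp(C\delta^{1/8}N^{2})
\]
pieces, on each of which $\Vert H\Vert_{2}\leq C\alpha$ and \eqref{eq:taylor} holds with $\alpha=\epsilon^{3/4}$.

\emph{The measure of a piece.} The error in \eqref{eq:taylor} is now $C\epsilon^{9/8}$. Write
\[
(r(U')-1)r(U)^{*}=(r(U')r(U)^{*}-1)+(1-r(U)^{*}),
\]
take skew-adjoint parts, and apply (i) to $U'$. We get $\Vert D_{U}H+H_{0}\Vert_{2}\leq\sqrt{m}\,\epsilon(1+o(1))$, where $H_{0}$ depends only on $U$. Also $\epsilon^{1/3}\Vert H\Vert_{2}\leq C\epsilon^{13/12}$. Therefore
\[
\Vert D_{U}H+H_{0}\Vert_{2}^{2}+\epsilon^{2/3}\Vert H\Vert_{2}^{2}\leq m\epsilon^{2}(1+o(1)).
\]
This confines $H$ to a translate of the ellipsoid $\langle(D_{U}^{*}D_{U}+\epsilon^{2/3})H,H\rangle\leq m\epsilon^{2}(1+o(1))$. By \eqref{eq:ball} and (iii), for large $N$ each piece has Haar measure at most
\[
\exp\Big(N^{2}\big(m(\log\epsilon-\tfrac{1}{4})-\Delta+o(1)\big)\Big).
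\]
Combining this with \eqref{eq:chiXi} and \eqref{eq:low1}, and letting $\epsilon\to0$, we obtain
\[
\limsup_{N\to\infty}\frac{1}{N^{2}}\log K_{\delta}(\Xi_{N}(\cO))\geq\Delta-C\delta^{1/8}.
\]
Now take the infimum over $\cO$ and let $\delta\to0$.
\end{proof}

\section{Applications.}

Recall \cite[Chapter 3]{L} that an $L^{2}$-acyclic finite $2$-complex of determinant class has $L^{2}$-torsion $\rho^{(2)}=\log\det d^{0}-\log\det d^{1}$. Here $d^{0}$ and $d^{1}$ are the $\ell^{2}$ coboundary maps of the universal cover, and $\det$ is the Fuglede--Kadison determinant. For the aspherical complex $Y$ we write $\rho^{(2)}(\Gamma)$.

\begin{lem}\label{lem:torsion}
The complex $Y$ is $L^{2}$-acyclic and of determinant class, and $\rho^{(2)}(\Gamma)=-\Delta$. If $q\geq2$, then
\[
-\frac{2\rho^{(2)}(\Gamma)}{m}\geq\log\frac{q}{4}-2-\frac{2\log(q+1)}{q}.
\]
In particular, $\rho^{(2)}(\Gamma)<0$ if $q\geq37$.
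\end{lem}

\begin{proof}
The subcomplex $T$, made of the maximal tree and the edge $x_{0}$, collapses to a circle whose fundamental group injects into $\Gamma$. It is therefore $L^{2}$-acyclic with torsion $0$. The relative complex of $(Y,T)$ consists of the single map $D$, which is a weak isomorphism of determinant class by Lemma \ref{lem:small}. The first statement now follows from the additivity of torsion in exact sequences \cite[Theorem 3.35]{L}.

Let $\mu_{c}$ be the spectral measure of $d^{1}d^{1*}$ at $\delta_{c}$. By Lemma \ref{lem:small}(a),
\[
\int\log x\,d\mu_{c}=\int\log\Big(x+\frac{q}{4}\Big)d\mu_{c}-\int_{0}^{q/4}\!\!\int\frac{d\mu_{c}(x)}{x+y}\,dy\geq\log\frac{q}{4}-2.
\]
Hence $2\log\det d^{1}\geq m(\log\frac{q}{4}-2)$.

Put $a_{i}=1/(q_{s_{i}}+1)$ and $n_{i}=n_{\{s_{i},s_{i+1}\}}$, with indices modulo $p$, so that $1/n_{i}\leq a_{i}a_{i+1}$. The complex $Y$ has $m/n_{i}$ vertices of type $\{s_{i},s_{i+1}\}$, and in $X$ such a vertex has degree at most $n_{i}$. Jensen's inequality for the graph Laplacian $d^{0*}d^{0}$ gives
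\[
\frac{2\log\det d^{0}}{m}\leq\sum_{i}\frac{\log n_{i}}{n_{i}}\leq\sum_{i}a_{i}a_{i+1}\log\frac{1}{a_{i}a_{i+1}}\leq\frac{2\log(q+1)}{q+1}\sum_{i}a_{i}.
\]
By \eqref{eq:euler}, $\sum_{i}a_{i}=1+\sum_{i}1/n_{i}\leq1+\frac{1}{q+1}\sum_{i}a_{i}$, so $\sum_{i}a_{i}\leq(q+1)/q$. This proves the inequality. Its right side is increasing in $q$, and at $q=37$ it exceeds $0.22-0.20>0$.
\end{proof}

\begin{thm}\label{thm:main}
Let $\Gamma$ be a group of Euler characteristic zero which acts freely, cocompactly and preserving types on a Fuchsian building. Then
\[
h(L(\Gamma))=-\rho^{(2)}(\Gamma).
\]
If every edge of the building lies in at least $38$ chambers, then $0<h(L(\Gamma))<\infty$.
\end{thm}

\begin{proof}
By Lemmas \ref{lem:upper} and \ref{lem:lower}, $h(L(\Gamma))=\Delta$. Now apply Lemma \ref{lem:torsion}.
\end{proof}

\begin{rem}
Neither soficity nor the determinant conjecture is used, since the proof constructs the microstates and bounds the small singular values directly. The number $38$ comes from crude estimates and is needed only for positivity.
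\end{rem}

The groups in Theorem \ref{thm:main} are torsion-free, hyperbolic and non-elementary, so their von Neumann algebras are II$_{1}$ factors. For a II$_{1}$ factor $M$ and its amplification $M^{t}$, we have $h(M^{t})=t^{-2}h(M)$ by \cite[Proposition 1.3]{HJK1}.

\begin{cor}\label{cor:rigid}
Let $\Gamma$ and $\Gamma'$ be as in Theorem \ref{thm:main}, possibly for different buildings. If $L(\Gamma')\cong L(\Gamma)^{t}$, then $\rho^{(2)}(\Gamma)=t^{2}\rho^{(2)}(\Gamma')$. In particular, $L^{2}$-torsion is a $W^{*}$-invariant on this class of groups, and $L(\Gamma)$ has trivial fundamental group whenever $\rho^{(2)}(\Gamma)\neq0$.
\end{cor}

\begin{proof}
Combine Theorem \ref{thm:main} with the amplification formula.
\end{proof}

The number $m$ of faces of $\Gamma\backslash X$ is the covolume of $\Gamma$, measured in chambers.

\begin{cor}\label{cor:covolume}
Let $X$ be a right-angled Fuchsian building satisfying \eqref{eq:euler}, with $q\geq37$. There is a constant $v_{X}>0$ such that
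\[
h(L(\Gamma))=v_{X}\operatorname{covol}(\Gamma)
\]
for every torsion-free, type-preserving uniform lattice $\Gamma$ of $X$. Thus two such lattices with isomorphic von Neumann algebras have the same covolume.
\end{cor}

\begin{proof}
The torsion is a linear combination of diagonal matrix entries of the logarithms of the Laplacians of $X$, with one term for each vertex and each face of $Y$. The type-preserving automorphisms of $X$ act transitively on chambers \cite{B1}, so these entries depend only on the type of the cell. The number of cells of type $J$ in $Y$ is $m/n_{J}$.
\end{proof}

\begin{cor}
Let $k\geq20$. Let $G$ be the graph product over a $2k$-cycle of cyclic groups whose orders alternate between $2k-2$ and $2k$, and let $\Gamma=[G,G]$. For each $n\geq1$, the group $\Gamma$ has a subgroup $\Gamma_{n}$ of index $n$. For any choice of these subgroups, $h(L(\Gamma_{n}))=n\,h(L(\Gamma))\in(0,\infty)$. The factors $L(\Gamma_{n})$ are pairwise non-isomorphic and have trivial fundamental group.
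\end{cor}

\begin{proof}
The group $G$ acts simply transitively on the chambers of the right-angled Fuchsian building over the $2k$-gon in which the numbers $q_{s}+1$ are the orders of the factors \cite{B1,D}. The cell stabilizers inject into the finite group $G/\Gamma$, so $\Gamma$ acts freely and cocompactly. The left side of \eqref{eq:euler} is
\[
1-\frac{k}{2k-2}-\frac{k}{2k}+\frac{2k}{2k(2k-2)}=0,
\]
and $q=2k-3\geq37$. Finally, $G$ maps onto the free product of two non-adjacent factors. The image of $\Gamma$ is a nontrivial free group, so $\Gamma$ has subgroups of every finite index. Now apply Corollaries \ref{cor:rigid} and \ref{cor:covolume}.
\end{proof}

\begin{conjecture}\label{conj}
Let $\Gamma$ be the fundamental group of a finite aspherical $2$-complex. Assume that $\Gamma$ is sofic and that all its $L^{2}$-Betti numbers vanish. Then $h(L(\Gamma))=-\rho^{(2)}(\Gamma)$.
\end{conjecture}

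\begin{rem}
For the fundamental group of a cusped hyperbolic $3$-manifold of finite volume, the conjecture predicts $h(L(\Gamma))=\operatorname{vol}/6\pi$. The geometry of the building enters our proof through Lemmas \ref{lem:main} and \ref{lem:small}(a). Both rely on a tree of galleries whose branches do not meet and along which $\sum_{w}q_{w}^{-1}$ diverges. We do not know a substitute for this tree in hyperbolic $3$-space.
\end{rem}

\end{document}
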